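\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\hh{\mathfrak h}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\va{\varphi}

\title[Wave propagators and entropy]{Global $L^p$ continuity of wave propagators and topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35S30; Secondary 35L05, 42B30, 37B40, 03C64}
\keywords{Fourier integral operators, global $L^p$ boundedness, entropy}

\begin{document}

\begin{abstract}
We study the growth in time of the constant in the sharp $L^p$ estimate of Seeger, Sogge and Stein for the wave equation. On every manifold of bounded geometry its exponential rate is at most $h|1/p-1/2|$, where $h$ is the topological entropy of the geodesic flow. Here $0<p<\infty$, with Hardy spaces for $p\le1$, and nothing is assumed about trapping, conjugate points or the sign of the curvature. On every closed manifold, $h$ is the least coefficient for which this holds for all $p$, and the Liouville entropy gives a lower bound for each $p$. The main step is a concentration theorem for the wave kernel, valid up to any multiple of the Ehrenfest time. Its proof combines Gaussian beams, Yomdin's parametrisations and o-minimality.
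\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the $L^p$ continuity of wave propagators when neither space nor time is confined to a compact set. We ask which feature of the coefficients decides how fast the norm of the propagator grows.

The local theory is classical. Peral \cite{Pe} and Miyachi \cite{Mi} showed that waves on $\R^n$ lose
\[
s_p=(n-1)\left|\frac1p-\frac12\right|
\]
derivatives in $L^p$. Seeger, Sogge and Stein \cite{SSS} proved the same bound for all non-degenerate Fourier integral operators. The weak type $(1,1)$ is due to Tao \cite{Tao}, and Hardy spaces with $p<1$ were treated by Peloso and Secco \cite{PS}.

Coriasco and Ruzhansky \cite{CR}, motivated by hyperbolic equations, asked what decay of the amplitude makes these estimates global in space. Further answers were given in \cite{DS,RS}. The Hardy spaces for Fourier integral operators, developed in \cite{HPR} and extended to manifolds of bounded geometry in \cite{LRSY}, also give global estimates in space. Since waves preserve these spaces, iteration yields a bound $Ce^{C|t|}$ with an unspecified rate.

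The actual dependence on time has been found mainly in the presence of symmetry. On $\R^n$ it is polynomial, by scaling. For the shifted wave equation on rank one symmetric spaces, Ionescu \cite{Io} obtained an explicit exponential rate by spherical analysis; see also \cite{BTV}. We know of no such result for general variable coefficients.

Our aim is to show that the general answer is given by the entropy of the geodesic flow. At frequencies $\la\ge e^{Ct}$, with $C$ large, geometric optics applies, and the area of a wave front is controlled by Yomdin's theorem \cite{Yo}. The difficulty lies at lower frequencies, where $t$ exceeds the Ehrenfest time $c\log\la$ at which the general semiclassical approximations stop, see \cite{BGP,CoR}. Longer logarithmic times have been reached under hyperbolicity assumptions, notably by Anantharaman \cite{An} and by Nonnenmacher and Zworski \cite{NZ}. We reach them for every smooth metric, by estimating the algebraic complexity of the kernel.

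We write $f\lesssim g$ if $f\le Cg$. Constants may depend on the manifold and on fixed parameters such as $p$, $\ep$, $A$, $N$, but not on the time, the frequency or the points involved. The ball with centre $y$ and radius $r$ is $B_r(y)$, and $|E|$ is the volume of $E$.

\section{Main results}

Let $M$ be a complete connected smooth Riemannian manifold of dimension $n\ge2$ with bounded geometry: the injectivity radius is positive, and the curvature and all its covariant derivatives are bounded. Examples are closed manifolds, their coverings, and $\R^n$ with a uniformly elliptic metric whose coefficients are bounded with all derivatives. After rescaling we assume that the injectivity radius exceeds $100n$.

Fix uniformly locally finite normal charts $\kappa_\alpha:(-2,2)^n\to M$ and functions $\chi_\alpha$ with uniformly bounded derivatives, supported in the \emph{cores} $\kappa_\alpha([-1,1]^n)$, such that $\sum\chi_\alpha^2=1$. Set
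\[
\|f\|_{W^{s,p}}^p=\sum_\alpha\big\|\langle D\rangle^{s}\big((\chi_\alpha^2f)\circ\kappa_\alpha\big)\big\|^p_{\hh^p(\R^n)},\qquad 0<p<\infty,
\]
where $\hh^p$ is the local Hardy space \cite{Go}, equal to $L^p$ for $p>1$. For $p>1$ this is the usual Sobolev norm \cite{Tr}. We write $\hh^p(M)=W^{0,p}$.

Let $\Phi_t$ be the geodesic flow on $SM$, and let $d_T(v,w)=\max_{0\le t\le T}d(\Phi_tv,\Phi_tw)$. Let $\mathsf N(T,\delta)$ be the least number such that every unit ball of $SM$ is covered by that many sets of $d_T$-diameter at most $\delta$. The entropy is
\[
h=\lim_{\delta\to0}\limsup_{T\to\infty}\frac1T\log\mathsf N(T,\delta)<\infty .
\]
If $M$ covers a closed manifold $M_0$, this is the usual topological entropy of the geodesic flow of $M_0$.

Put $P=\sqrt{-\Delta}$. The solution of the wave equation with data $u_0,u_1\in C_0^\infty(M)$ is $u(t)=\cos(tP)u_0+P^{-1}\sin(tP)u_1$.

\begin{thm}\label{thm:main}
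Let $0<p<\infty$ and $\ep>0$. Then, for all $t\in\R$,
\begin{equation}\label{eq:main}
\|u(t)\|_{L^p(M)}\le C e^{\left(h\left|\frac1p-\frac12\right|+\ep\right)|t|}\big(\|u_0\|_{W^{s_p,p}}+\|u_1\|_{W^{s_p-1,p}}\big).
\end{equation}
\end{thm}

The loss of derivatives is exactly the local one. To discuss the rate, let $\cM_p(T)$ be the least factor that can stand in front of the norms of the data in \eqref{eq:main} for all $|t|\le T$, and set
\[
\gamma_p=\limsup_{T\to\infty}\frac1T\log\cM_p(T).
\]

\begin{thm}\label{thm:sharp}
Let $M$ be a closed manifold $M_0$ or a Riemannian covering of it, and let $h_L$ be the entropy of the normalised Liouville measure on $SM_0$. Then
\[
h_L\left|\frac1p-\frac12\right|\le\gamma_p\le h\left|\frac1p-\frac12\right|,\qquad 0<p<\infty,
\]
and
\[
h=\lim_{p\to0}p\gamma_p=\sup_{p\ne2}\frac{\gamma_p}{|1/p-1/2|}.
\]
\end{thm}

Thus on none of these manifolds can $h$ be lowered in Theorem \ref{thm:main} for all $p$ at once. The constants grow subexponentially for all $p$ if and only if $h=0$. If $h_L=h$, as for closed hyperbolic manifolds, every $\gamma_p$ is determined. There are metrics on the two-torus with $h_L>0$ \cite{BD}, so smooth periodic coefficients on $\R^2$ can produce exponential growth for every $p\neq2$.

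When $h_L<h$ we do not determine the individual numbers $\gamma_p$ in general. We can do so in negative curvature for $p\le1$. Let $\psi^u(v)$ be the trace of the second fundamental form of the unstable horosphere of $v$, and let $\Pr$ denote topological pressure.

\begin{thm}\label{thm:neg}
If $M$ is closed and has negative sectional curvature, then $\gamma_p=\frac1p\Pr(-\frac p2\psi^u)$ for $0<p\le1$.
\end{thm}

Theorem \ref{thm:main} rests on a statement about the kernel. Let $m$ be smooth, real and supported in $[1/2,2]$, and let $K_\la(t,x,y)$ be the kernel of $\cos(tP)m(P/\la)$. Its $L^2$ norm in $x$ is $O(\la^{n/2})$. All our upper bounds are uniform for $m$ in a bounded subset of $C^\infty$.

\begin{thm}\label{thm:conc}
Let $A,\ep>0$. For all $\la\ge1$, $0\le t\le A\log\la$ and $y\in M$ there is a measurable set $E\subset M$ such that
\[
\|K_\la(t,\cdot,y)\|_{L^2(M\setminus E)}\lesssim\la^{-A},\qquad
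|E\cap B_r(x)|\lesssim\la^{-1+\ep}e^{ht}\min(r,1)^{n-1}
\]
for all $x\in M$ and $r>0$. In particular, $|E|\lesssim\la^{-1+\ep}e^{ht}$.
\end{thm}

The proof goes as follows. For $\tau\le c\log\la$ we approximate the kernel of $\cos(\tau P)$ by $\la^\ep e^{h\tau}$ integrals of semialgebraic functions of bounded complexity. This description survives a bounded number of compositions, so it reaches the time $A\log\la$. By o-minimality, each such integral can oscillate at frequency $\la$ only near a bounded number of points of each coordinate line.

The use of o-minimality to bound the number of monotonicity intervals of a parameter integral comes from the work of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} on oscillatory integrals. To remove the factor $\la^\ep$ in Theorem \ref{thm:main} we treat the caustics separately, in the spirit of \cite{Tao}. We then sum over frequencies by the atomic argument of \cite{SSS}, with a logarithmic count of scales as in \cite{PRS}.

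\section{Proof of Theorem \ref{thm:conc}}

We may assume that $\la$ is large and $\ep$ is small. Fix a real radial $\chi_0\in C_0^\infty(\{|z|<1\})$ equal to $1$ near $0$. We use the semiclassical functional calculus \cite[Chapter 14]{Zw}, which is uniform by bounded geometry and finite speed of propagation. For even $\psi\in C_0^\infty(\R)$, the kernel of $\psi(P/\la)$ is $k_\la+\tilde k_\la$, where, for all $j$ and $L$,
\begin{gather}
|\nabla^jk_\la(x,y)|\lesssim\la^{n+j}(1+\la d(x,y))^{-L},\qquad\|\nabla_y^j\tilde k_\la(\cdot,y)\|_2\lesssim\la^{-L},\label{eq:fc1}\\
k_\la(\exp_yz,y)=\frac{\chi_0(z)}{(2\pi)^n}\int e^{iz\cdot\xi}\big(\psi(|\xi|/\la)+\la^{-1}a_{y,\la}(\xi/\la)\big)\,d\xi.\label{eq:fc2}
\end{gather}
Here $k_\la$ vanishes for $d(x,y)\ge1$, and the $a_{y,\la}$ are bounded in $C^\infty$ and supported in $\{|\xi|\in\supp\psi\}$.

Let $X$ be the bundle of orthonormal frames $e=(y;e_1,\dots,e_n)$, and let $n_X=\dim X$. We also write $\Phi_t$ for parallel transport of $e$ along the geodesic with direction $e_1$. We give $X$ a uniform atlas of product charts $e=(y,u)\in(-2,2)^{n_X}$ over the $\kappa_\alpha$, with cores $[-1,1]^{n_X}$.

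In the parallel frame, normal Jacobi fields solve $\ddot Y+RY=0$, where $R=R(\Phi_te)$ is a real symmetric matrix of size $n-1$. Let $U(t,e)$ be the fundamental matrix of this system. From now on $Y$ is the matrix solution with $Y(0)=0$, $\dot Y(0)=I$, and $J=|\det Y|$. Thus $J(s,\omega)$ is the Jacobian of $(s,\omega)\mapsto\exp_y(s\omega)$, $\omega\in S_yM$. By Gronwall's inequality, $\|d\Phi_t\|,\|U\|\le e^{\Lambda|t|}$ for some $\Lambda$, and the derivatives of $\Phi$ and $U$ of order at most $k$ are bounded by $e^{C_k(1+|t|)}$.

We begin with two lemmas on the flow. The first is a form of Yomdin's theorem.

\begin{lemma}\label{lem:yomdin}
Let $\ep>0$. For $T\ge0$ and $y\in M$,
\begin{equation}\label{eq:vol}
\int_{S_yM}J(T,\omega)\,d\omega+|B_T(y)|\lesssim e^{(h+\ep)T}.
\end{equation}
For $0<\delta\le1$, each core in $X$ is covered by $O(\delta^{-n_X}e^{(h+\ep)T})$ sets of $d_T$-diameter at most $\delta$, with a constant independent of $\delta$.
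\end{lemma}

\begin{proof}
We use the Yomdin--Gromov lemma \cite{Yo,Gr}. It says that if $f:[0,1]^j\to\R^{2n-1}$ has $k$-th derivatives bounded by $L\ge1$, then the preimage of the unit ball is covered by the images of at most $C_kL^{j/k}$ maps $\psi:[0,1]^j\to[0,1]^j$, such that the derivatives of $\psi$ and $f\circ\psi$ of orders $1,\dots,k$ have norm at most $1$.

Let $\sigma:[0,1]^j\to SM$ range over maps with uniformly bounded derivatives of each order. Choose $k$ with $\Lambda j/k<\ep/2$, then a large $\tau$, then a small $\delta_0$. The image of $\sigma$ is covered by $O(e^{(h+\ep)T})$ sets of $d_T$-diameter at most $\delta_0$. Fix one of them and an orbit starting in it. At the times $0,\tau,2\tau,\dots$ use normal coordinates centred on this orbit and magnified by $1/\delta_0$. On a ball of fixed radius, the derivatives of $\Phi_\tau$ of orders $1,\dots,k$ are then at most $2e^{\Lambda\tau}$.

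Cut $\sigma$ into $O(1)$ pieces whose derivatives of these orders are at most $1$. Apply the Yomdin--Gromov lemma after each step, discarding the pieces that miss the unit ball. A step multiplies the number of pieces by at most $C_k'e^{\Lambda\tau j/k}\le e^{\ep\tau}$. Hence $[0,1]^j$ is covered by the images of $O(e^{(h+2\ep)T})$ maps $\psi$ such that $\psi$ and all $\Phi_t\circ\sigma\circ\psi$, $0\le t\le T$, are uniformly Lipschitz.

Let $\sigma$ run through charts of $S_yM$. The area formula gives the bound for $\int J$, and integration in $T$ gives the volume bound. Next let $\sigma$ be the projection of a chart of $X$. Since the curvature is bounded, the transported frames are $O(1+T)$-Lipschitz on each piece. Subdivide into cubes of side $c\delta/(1+T)$ and rename $\ep$.
\end{proof}

A semialgebraic set has \emph{complexity} at most $D$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$ in at most $D$ variables. The coefficients are unrestricted. The complexity of a function is that of its graph. Sums, products, quotients, compositions and passage to connected components preserve bounded complexity, and the number of components is bounded as well \cite{vdD}.

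\begin{lemma}\label{lem:cells}
Let $A,\ep>0$, and let $G$ be a vector-valued function on $X$, bounded with all derivatives. There are $\eta\in(0,\ep)$ and $D$ such that the following holds for $0\le\tau\le\log\la$ and $\delta=\la^{-\eta}$. Each core in $X$ splits into $O(\la^\ep e^{h\tau})$ disjoint connected semialgebraic sets $\cC$ of complexity at most $D$, and $[0,\tau]$ splits into $O(\la^\ep)$ intervals $I$, so that:
\begin{enumerate}
\item $\cC$ and $\Phi_\tau\cC$ have diameter $O(\delta)$;
\item the map $\Phi_\tau$ on $\cC$, written in a chart, and the functions $G(\Phi_se)$ and $U(s,e)$ on $I\times\cC$, differ from polynomials of degree at most $D$ by $O(\la^{-A})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=\ep/(n_X+1)$. Choose $k$ with $\eta(k-1)\ge A+2\Lambda+1$, then an integer $n_1\ge2C_k/\eta$, and put $\tau'=\tau/n_1$. For times up to $\tau'$, the derivatives of $\Phi$, $G\circ\Phi$ and $U$ of order at most $k$ are $O(\delta^{-1/2})$, provided $C_k$ is taken large enough.

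Tile every chart by half-open cubes $Q$ of side $\delta$. The set $\Phi_{\tau'}Q$ has diameter $O(\delta^{1/2})$. Select a chart whose core meets it, and in that chart replace $\Phi_{\tau'}|_Q$ by its Taylor polynomial of degree $k-1$. This defines a piecewise polynomial map $f$ on the disjoint union of neighbourhoods of the cores. It can be iterated, and
\[
d(f^je,\Phi_{j\tau'}e)\lesssim\la^\Lambda\delta^{k-1/2}\lesssim\min(\delta,\la^{-A}),\qquad j\le n_1 .
\]
Partition the given core according to the sequence of cubes containing $e,fe,\dots,f^{n_1}e$. Each part has bounded complexity, and on it every $f^j$ is a polynomial of bounded degree. A set of $d_\tau$-diameter at most $\delta$ meets $O(1)$ parts, since there are $O(1)$ possible cubes at each of the $n_1+1$ times. By Lemma \ref{lem:yomdin} there are $O(\delta^{-n_X}e^{(h+\eta)\tau})=O(\la^\ep e^{h\tau})$ non-empty parts. Take their connected components.

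Split each $[j\tau',(j+1)\tau']$ into intervals of length at most $\delta$. For $s=j\tau'+s'$ we have $G(\Phi_se)=G(\Phi_{s'}\Phi_{j\tau'}e)$ and
\[
U(s,e)=U(s',\Phi_{j\tau'}e)\,U(\tau',\Phi_{(j-1)\tau'}e)\cdots U(\tau',e).
\]
Replace each $\Phi_{i\tau'}e$ by $f^ie$, and each factor by its Taylor polynomial. The total error is $O(\la^{2\Lambda}\delta^{k-1})=O(\la^{-A})$.
\end{proof}

We call a function \emph{$D$-elementary} if it has the form
\[
G(x)=\int_{[0,1]^j}g(x,\vartheta)\,d\vartheta,
\]
where $g$ is complex-valued, semialgebraic of complexity at most $D$, bounded by $\la^D$, and zero for $|x|>D$. An operator with a $D$-elementary kernel takes $D$-elementary functions to $D'$-elementary ones, where $D'$ depends only on $D$.

\begin{lemma}\label{lem:omin}
Let $G$ be $D$-elementary and $k\ge1$. On each line parallel to a coordinate axis there is a set $S$ of at most $C(D,k)$ points, off which the restriction of $G$ is $C^k$ and satisfies
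\[
|G^{(k)}(s)|\le C_k\|G\|_\infty\,d(s,S)^{-k}.
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is real. The bounded functions of complexity at most $D$ form finitely many semialgebraic families, parametrised by their coefficients. By \cite{CLR,CM}, the integral of such a family is a sum of products of globally subanalytic functions and their logarithms, jointly in $x$ and the coefficients. It is therefore definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DMM}. The monotonicity and uniform finiteness theorems \cite{vdD} give a set $S$ of bounded cardinality such that $G$ is $C^k$ and $G^{(k)}$ is monotone on each complementary interval.

Let $r=d(s,S)/2$. On one of $[s-r,s]$ and $[s,s+r]$, the function $G^{(k)}$ has constant sign and modulus at least $|G^{(k)}(s)|$. The $k$-th difference with step $r/k$ on that interval gives $(r/k)^k|G^{(k)}(s)|\le2^k\|G\|_\infty$.
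\end{proof}

We next construct Gaussian beams. The construction is classical \cite{Ra,CoR}, but we need the algebraic form of the coefficients. Fix an integer $l\ge1$, and let $Z$ solve the Jacobi equation with $Z(0)=I$, $\dot Z(0)=ilI$. The constant Wronskians are
\begin{equation}\label{eq:wr}
Z^T\dot Z=\dot Z^TZ,\qquad Z^*\dot Z-\dot Z^*Z=2ilI,\qquad Z^T\dot Y-\dot Z^TY=I .
\end{equation}
Hence $\|Z^{-1}\|\le e^{C(1+|t|)}$, the matrix $\Gamma=\dot ZZ^{-1}$ is symmetric, and $\im\Gamma=l(ZZ^*)^{-1}$. Let $z=(z_1,z')$ be the normal coordinates of $x$ in the frame $\Phi_te$, and set
\[
\va=z_1+\frac{il}2z_1^2+\frac12\Gamma z'\cdot z',\qquad\text{so that}\qquad\im\va\ge e^{-C(1+|t|)}|z|^2 .
\]

Let $\cA$ be the smallest algebra of functions of $(t,e)$ that is closed under $f\mapsto\int_0^tf$ and contains the following generators: the entries of $U$, the function $1/\det Z$, and all $G(\Phi_te)$ with $G$ bounded with all derivatives. It is closed under $\partial_t$. Each derivative of each of its elements is bounded by some $e^{C(1+|t|)}$.

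\begin{prop}\label{prop:beam}
For every $N$ there is a finite sum
\[
w_{e,\rho}(t,x)=\chi_0(z)e^{i\rho\va}(\det Z)^{-1/2}\Big(1+\sum_{1\le|\gamma|-2j\le N}f_{j\gamma}(t,e)\rho^jz^\gamma\Big),
\]
with $j\in\mathbb Z$, $f_{j\gamma}\in\cA$ and $f_{j\gamma}(0,e)=0$, such that for all $\rho>0$
\[
\|(\partial_t^2-\Delta)w_{e,\rho}(t)\|_2\le e^{C(1+|t|)}(1+\rho)\rho^{-N/2}.
\]
It depends on $e$ only through $(y,e_1)$, and $w_{e,\rho}(-t)=\overline{w_{-e,\rho}(t)}$.
\end{prop}

\begin{proof}
In the coordinates $(t,z)$, the time derivative at fixed $x$ is $\mathcal D=\partial_t-v\cdot\partial_z$, where $v=(1,0,\dots,0)+O(|z|^2)$. The coefficients of $\Box=\mathcal D^2-\Delta$ are functions of $(z,\Phi_te)$, bounded with all derivatives. The expansion of Jacobi fields gives
\[
g^{11}=1+\tfrac13Rz'\cdot z'+O(|z|^3),\qquad v_1=1-\tfrac13Rz'\cdot z'+O(|z|^3).
\]
Since $\dot\Gamma+\Gamma^2+R=0$, it follows that $(\mathcal D\va)^2-g(\nabla\va,\nabla\va)=O(|z|^3)$. Also $\Box\va=-\tr\Gamma$ at $z=0$. We have
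\begin{align*}
e^{-i\rho\va}\Box(e^{i\rho\va}a)={}&-\rho^2\big((\mathcal D\va)^2-g(\nabla\va,\nabla\va)\big)a\\
&+i\rho\big(2\mathcal D\va\,\mathcal Da-2g(\nabla\va,\nabla a)+a\Box\va\big)+\Box a .
\end{align*}
Give $\rho^jz^\gamma$ the weight $|\gamma|-2j$. After Taylor expansion in $z$, this operator is $-2i\rho\sum_{k\ge0}\cL_k$, where $\cL_k$ raises weights by $k$, has coefficients in $\cA[z,\rho^{\pm1}]$, and
\[
\cL_0=\partial_t+\Gamma z'\cdot\partial_{z'}+\tfrac12\tr\Gamma+\frac1{2i\rho}\Delta_{z'} .
\]
Take $a_0=(\det Z)^{-1/2}$, continued from the value $1$ at $t=0$. For $1\le k\le N$ solve $\cL_0a_k=-\sum_{i=1}^k\cL_ia_{k-i}$ with $a_k(0)=0$. The last term of $\cL_0$ lowers the degree in $z$. The other terms, evaluated at $z'=Z\zeta$, equal
\[
(\det Z)^{-1/2}\frac{d}{dt}\big[(\det Z)^{1/2}a(t,z_1,Z\zeta)\big].
\]
Descending induction on the degree therefore gives a unique solution of weight $k$ in $(\det Z)^{-1/2}\cA[z,\rho^{\pm1}]$.

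With $a=\sum_{k\le N}a_k$, the residual is $\rho e^{i\rho\va}$ times terms of weight at least $N+1$, Taylor remainders included, plus terms containing derivatives of $\chi_0$. For $\rho\ge1$ the estimate follows from $|z|^k|e^{i\rho\va}|\le e^{C_k(1+|t|)}\rho^{-k/2}$. For $\rho\le1$ it follows from $j\ge-N/2$. The two symmetries follow from uniqueness.
\end{proof}

For a real function $b$ set
\[
V_l[b](t,x,y)=(2\pi)^{-n}\int_{S_yM}\int_0^\infty w_{e,\rho}(t,x)\,b(\rho)\rho^{n-1}\,d\rho\,de_1 .
\]
The even part in $t$ of a beam has Cauchy data $(w_{e,\rho}(0),0)$, and the even part of $V_l[b]$ is $\re V_l[b]$. By Duhamel's formula,
\begin{multline}\label{eq:duh}
\|\cos(tP)V_l[b](0,\cdot,y)-\re V_l[b](t,\cdot,y)\|_2\\
\le e^{C(1+|t|)}\int_0^\infty|b(\rho)|(1+\rho)\rho^{n-1-N/2}\,d\rho .
\end{multline}
Moreover,
\begin{equation}\label{eq:init}
V_l[b](0,\exp_yz,y)=\frac{\chi_0(z)}{(2\pi)^n}\int e^{iz\cdot\xi-l|\xi||z|^2/2}\,b(|\xi|)\,d\xi .
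\end{equation}

Let $\iota:L^2(M)\to\bigoplus_\alpha L^2(\R^n)$ be the isometry $(\iota f)_\alpha=(\det g)^{1/4}(\chi_\alpha f)\circ\kappa_\alpha$.

\begin{prop}\label{prop:block}
For every $A>0$ there is $c>0$ such that for every $\ep>0$ there is $D$ with the following property. For $0\le\tau\le c\log\la$ there is an operator $\mathcal B=(\mathcal B_{\alpha\beta})$ on $\bigoplus L^2(\R^n)$, of norm $O(1)$, such that:
\begin{enumerate}
\item $\|\mathcal B\iota f-\iota\cos(\tau P)f\|\lesssim\la^{-A}\|f\|_2$ whenever $f$ has $P$-spectrum in $[\la/2,2\la]$;
\item the kernels of the $\mathcal B_{\alpha\beta}$ are sums of $D$-elementary functions, and for each $\beta$ the total number of terms, over all $\alpha$, is $O(\la^\ep e^{h\tau})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an integer $N\ge4(A+n+1)$ and put
\[
b(\rho)=\frac1{(N-1)!}\int_{\la^{-3/2}}^{\la^{-1/2}}(\sigma\rho)^Ne^{-\sigma\rho}\,\frac{d\sigma}\sigma .
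\]
Then $|\rho^jb^{(j)}(\rho)|\lesssim\min(1,(\rho\la^{-1/2})^N)$. Let $\Pi$ be the pseudo-differential operator whose kernel is the right side of \eqref{eq:init} with $l=0$. Its norm on $L^2$ is $O(1)$. The function $1-b$ is the sum of the integrals over $\sigma>\la^{-1/2}$ and over $\sigma<\la^{-3/2}$. These are symbols of orders $-N$ and $N$, with seminorms $O(\la^{N/2})$ and $O(\la^{-3N/2})$. Here the region $|\xi|\le1$ contributes a smoothing operator and needs no regularity. Sobolev continuity gives $\|f-\Pi f\|_2\lesssim\la^{-N/2}\|f\|_2$ for $f$ as in (1). So it suffices to approximate $\iota\cos(\tau P)\Pi\iota^*$ in norm to within $O(\la^{-A})$.

Define $c_l$ by $\sum_{l=1}^Nc_ls^l=1-(1-s)^N$, and let $V=\sum c_lV_l[b]$. By \eqref{eq:init}, the kernel of $\Pi$ minus $V(0)$ equals
\[
\frac{\chi_0(z)}{(2\pi)^n}\int e^{iz\cdot\xi}\big(1-e^{-|\xi||z|^2/2}\big)^Nb(|\xi|)\,d\xi .
\]
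After integration by parts, a dyadic shell $|\xi|\sim\mu$ contributes at most
\[
C\mu^n\min\big(1,(\mu\la^{-1/2})^N\big)\,(\mu|z|^2)^N(1+\mu|z|)^{-2N}.
\]
The sum over $\mu$ is $O(\la^{(n-N)/2})$. By \eqref{eq:duh}, the kernel of $\cos(\tau P)\Pi$ thus differs from $\re V(\tau)$ by at most $e^{C(1+\tau)}\la^{n-N/4}$ in $L^2(dx)$, for every $y$. Both kernels vanish for $d(x,y)>\tau+1$. By the Cauchy--Schwarz inequality the same bound, with a larger $C=C(N)$, holds in operator norm. It is $O(\la^{-A})$ if $c=\min(1,1/C)$.

It remains to approximate $\re V(\tau)$. Write the integral over $S_yM$ as one over the fibre of $X$, use a partition of unity in the fibre, and integrate in $\rho$ explicitly. In the charts $\alpha,\beta$ the kernel becomes a sum of $O(1)$ terms
\begin{equation}\label{eq:term}
\re\iint H(x,e,\Phi_\tau e)\,\frac{\sigma^{N-1}}{(\sigma-i\va)^k}\,(\det Z)^{-1/2}f(\tau,e)\,d\sigma\,du,\qquad e=(y,u).
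\end{equation}
Here $k$ is a positive integer and $f\in\cA$. The function $H$ is bounded with all derivatives, and vanishes unless $x$ and $e$ lie in the cores and $|z|\le1$. Since $\int_0^tf=t\int_0^1f(t\vartheta)\,d\vartheta$, the function $f(\tau,e)$ is the integral over a fixed cube of a polynomial in $\tau$, $\vartheta$ and finitely many generators of $\cA$, evaluated at times $\tau\vartheta^\gamma$.

Apply Lemma \ref{lem:cells}, with parameters $A'$ and $\ep'$, to the functions $G$ that occur. Split the integrand according to the set $\cC$ containing $e$, the intervals containing the times $\tau\vartheta^\gamma$, and the cube of side $\delta$ containing $x$. For a given $\cC$ only $O(1)$ charts $\alpha$ occur. So for fixed $\beta$ there are $O(\la^{C\ep'}e^{h\tau})$ pieces, with $C$ depending only on $N$ and $M$.

On each piece replace $U$ and the $G\circ\Phi$ by their polynomials. By Taylor's formula, $z$ and $H$ can also be replaced by polynomials of bounded degree in $(x,e)$, with error $O(\la^{-A'})$. If $\varpi$ is the polynomial replacing $\det Z(\tau)$, replace $(\det Z)^{-1/2}$ by the nearby continuous square root of $1/\varpi$. Its graph is a connected component of $\{(e,\zeta):e\in\cC,\ \zeta^2\varpi(e)=1\}$, so it has bounded complexity.

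All quantities involved are $O(\la^C)$, while $|\det Z|\gtrsim\la^{-C}$ and $|\sigma-i\va|\ge\la^{-3/2}$. Hence each piece is now elementary, and \eqref{eq:term} has changed by $O(\la^{C-A'})$, with $C$ independent of $A'$ and $\ep'$. The kernels vanish for $d(x,y)>\tau+C$, so Schur's test gives an error of the same form in operator norm. Take $A'$ large and $\ep'$ small.
\end{proof}

\noindent\textit{Conclusion of the proof of Theorem \ref{thm:conc}.}
Use Proposition \ref{prop:block} with $A+n$ in place of $A$. Having obtained $c$, fix an integer $n_0\ge A/c$, put $\tau=t/n_0$, and use $\ep/(2n_0)$ in place of $\ep$.

Let $f=m(P/\la)\delta_y$. By \eqref{eq:fc1}, $\iota f$ is within $O(\la^{-A})$ of a sum $\tilde f$ of $O(\la^{\ep/2})$ elementary functions. Indeed, with $\eta=\ep/(4n)$, we may discard the part at distance more than $\la^{-1+\eta}$ from $y$, and use Taylor polynomials on cubes of side $\la^{-1-\eta}$.

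Let $\mathsf T$ be the Chebyshev polynomial of degree $n_0$, so that $\cos(tP)=\mathsf T(\cos\tau P)$. Put $K=K_\la(t,\cdot,y)$ and $F=\mathsf T(\mathcal B)\tilde f$. Since $\cos(\tau P)$ preserves the spectral support and $\|\mathcal B\|\lesssim1$, we have
\[
\|\iota K-F\|\lesssim\la^{-A}.
\]
The components $F_\alpha$ consist altogether of $O(\la^\ep e^{ht})$ functions which are $D$-elementary for some fixed $D$.

Let $k$ be large. Choose a piecewise polynomial $\theta\in C^k(\R)$, supported in $[-1,1]$, with integral $1$ and vanishing moments of orders $1,\dots,k-1$. Put $\ell=\la^{-1+\ep}$. Let $S_i$ be convolution with $\ell^{-1}\theta(\cdot/\ell)$ in the $i$-th variable, and let $S=S_1\cdots S_n$. Then
\[
\|S\iota K\|\lesssim\ell^{-k}\|K\|_{H^{-k}}\lesssim\la^{n/2-\ep k}.
\]
Up to an error $O(\la^{-A})$ in norm, we therefore have
\[
\iota K=(I-S)F=\sum_{i=1}^n(I-S_i)S_1\cdots S_{i-1}F .
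\]
The right side has $O(\la^\ep e^{ht})$ terms $(I-S_i)G$. Each $G$ is elementary with a complexity depending on $k$, but $\|G\|_\infty\lesssim\la^D$ with the same $D$ as before. By Lemma \ref{lem:omin} and Taylor's formula,
\[
|(I-S_i)G|\le C\la^{D-\ep k}
\]
on each line in the $i$-th direction, except within $2\la^\ep\ell$ of $O(1)$ points.

Let $E\subset M$ be the union, over all terms, of the parts of the cores where this inequality fails. Since $e^{ht}\le\la^{Ah}$, a large $k$ gives $\|K\|_{L^2(M\setminus E)}\lesssim\la^{-A}$. By Fubini's theorem each term contributes $O(\la^{-1+2\ep}\min(r,1)^{n-1})$ to $|E\cap B_r(x)|$. This proves the theorem with $3\ep$ in place of $\ep$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The factor $\la^\ep$ in Theorem \ref{thm:conc} is harmless for $\la\le e^{C(1+t)}$. At higher frequencies we remove it by stationary phase.

Fix $y\in M$ and $t\ge0$. Let $V=V_1[m(\cdot/\la)]$, with $N=n+4$. By \eqref{eq:fc2}, \eqref{eq:init} and integration by parts, $k_\la-V(0)=O(\la^{n-1}(1+\la|z|)^{-L})$. So \eqref{eq:duh} gives
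\begin{equation}\label{eq:KV}
\|K_\la(t,\cdot,y)-\re V(t,\cdot,y)\|_2\lesssim e^{Ct}\la^{n/2-1}.
\end{equation}
Let $\kappa>0$ be small and $\nu=\la^\kappa$. Exponents $C$ in $\nu^C$ will not depend on $\kappa$. Let $\Omega$ be the set of $\omega\in S_yM$ for which $Y(t,\omega)$ has a singular value at most $1/\nu$. Let $\Sigma$ be the $\nu^{-2}$-neighbourhood of $\exp_y(t\Omega)$, and put
\[
F(\sigma)=(2\pi)^{-\frac{n+1}2}\int e^{i\sigma\rho}m(\rho)\rho^{\frac{n-1}2}\,d\rho .
\]

\begin{lemma}\label{lem:sp}
There is $C_1$ such that, if $\kappa$ is small, $\la$ is large, $e^t\le\nu$ and $x\notin\Sigma$, then
\[
V(t,x,y)=\la^{\frac{n+1}2}\sum\zeta(t,\omega)J(t,\omega)^{-1/2}F(\la(s-t))+O(\nu^C\la^{n/2}).
\]
The sum is over the pairs $(s,\omega)$ with $\exp_y(s\omega)=x$ and $|s-t|\le\nu^{C_1}/\la$. For these pairs $J(s,\omega)\le2J(t,\omega)$. The function $\zeta$ has modulus $1$, is independent of $\la$, and is continuous where $J\ne0$.
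\end{lemma}

\begin{proof}
By integration by parts in $\rho$, the directions with $|\va|\ge\nu/\la$ contribute $O(\la^{-L})$ for every $L$. For any other contributing direction $\omega_0$ we have $|z|\le\nu^C\la^{-1/2}$ and $|z_1|\le\nu^C/\la$. Since $x\notin\Sigma$, it follows that $\omega_0\notin\Omega$.

In the coordinates $z$, the map $(s,\omega)\mapsto\exp_y(s\omega)$ has differential $\mathrm{diag}(1,Y)$ at $(t,\omega_0)$. The inverse matrix has norm at most $\nu$, and the second derivatives of the map are $O(\nu^C)$. By the inverse function theorem, the map is injective on a ball of radius $\nu^{-C}$, and takes the value $x$ at a point $(s,\omega)$ with
\[
|\omega-\omega_0|\le\nu^{C_1}\la^{-1/2},\qquad|s-t|\le\nu^{C_1}/\la .
\]
Conversely, every pair in the sum has $\omega\notin\Omega$. Hence $J(s,\omega)\le2J(t,\omega)$, and by local injectivity the directions in the sum are $\nu^{-C}$-separated. We may thus restrict the integral to $O(\nu^C)$ disjoint caps of radius $\nu^{C_1}\la^{-1/2}$, centred at these directions.

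Let $\vartheta$ be normal coordinates on one cap. When $s=t$ we have $z'=-Y\vartheta$ to first order and, by Gauss's lemma, $z_1=-\frac12\dot Y\vartheta\cdot Y\vartheta$ to second order. On the cap, therefore,
\[
\va=s-t+\tfrac12Q\vartheta\cdot\vartheta+O(\nu^C\la^{-3/2}),\qquad Q=Y^T(\Gamma Y-\dot Y).
\]
By \eqref{eq:wr}, $Q=-Y^T(Z^T)^{-1}$. So $|\det Q|=J/|\det Z|$, and $\im Q=Y^T(\im\Gamma)Y\ge\nu^{-C}$ with $C$ independent of $C_1$. The amplitude is $(\det Z)^{-1/2}+O(\nu^C\la^{-1/2})$, with $Z$ taken at the centre. These errors contribute $O(\nu^C\la^{n/2})$. If $C_1$ is large, the remaining Gaussian integral can be extended to $\R^{n-1}$, where it equals $(2\pi/\rho)^{(n-1)/2}\det(-iQ)^{-1/2}$. Integration in $\rho$ gives the formula.
\end{proof}

Now fix $0<p\le1$ and a small $\ep>0$. Put
\[
q=1-\frac p2,\qquad\Theta=e^{(h+\ep)qt},\qquad W_t(y)=\exp_y(tS_yM),
\]
and, for $r\ge0$,
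\[
I_\la(r)=\la^{1-\frac{p(n+1)}2}\int_{x\in B_{t+10}(y),\ d(x,W_t(y))\ge r}|K_\la(t,x,y)|^p\,dx .
\]

\begin{prop}\label{prop:kernel}
There are $C_2,\kappa'>0$ such that
\begin{align}
I_\la(0)&\lesssim\Theta&&\text{if }\la\ge e^{\ep t},\label{eq:Ia}\\
I_\la(r)&\lesssim\frac1{1+\la r}\int_{S_yM}J(t,\omega)^q\,d\omega+\la^{-\kappa'}&&\text{if }\la\ge e^{C_2(1+t)}.\label{eq:Ib}
\end{align}
The integral in \eqref{eq:Ib} is $O(\Theta)$.
\end{prop}

\begin{proof}
The last assertion follows from \eqref{eq:vol} and H\"older's inequality. H\"older's inequality also shows that any set $E'$ contributes $O((\la|E'|)^q)$ to $I_\la$.

We first prove \eqref{eq:Ib}, choosing $\kappa$ small and then $C_2$ large. Take $E$ from Theorem \ref{thm:conc}, with $\kappa/4$ in place of $\ep$ and with $A$ large. Then $|E|\lesssim\nu/\la$, and the complement of $E$ contributes $O(\la^{-1})$.

Cover $\Omega$ by $O(\nu^{n-1})$ caps of radius $1/\nu$ centred in $\Omega$. By Taylor's formula, the image of each cap lies within $e^{C(1+t)}\nu^{-2}$ of an $(n-2)$-dimensional disc of radius $e^{C(1+t)}/\nu$. So $\Sigma$ is covered by $e^{C(1+t)}\nu^{2n-3}$ balls of radius $\nu^{-2}$, and
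\[
|E\cap\Sigma|\lesssim e^{C(1+t)}\nu^{2n-3}\la^{-1+\kappa/4}\nu^{-2(n-1)}\lesssim\la^{-1-\kappa/2}.
\]
This set contributes $O(\la^{-q\kappa/2})$.

On $E\setminus\Sigma$ we use \eqref{eq:KV} and Lemma \ref{lem:sp}. Their errors contribute $O(\nu^C\la^{-p/2})$. In the main term, $|s-t|\ge d(x,W_t(y))\ge r$. Since $p\le1$, the area formula bounds its contribution by
\[
2\la\int_{S_yM}\int_{|s-t|\ge r}J(t,\omega)^{q}\,|F(\la(s-t))|^p\,ds\,d\omega .
\]
As $F$ is a Schwartz function, this proves \eqref{eq:Ib}, and also \eqref{eq:Ia} in the same range.

If $e^{\ep t}\le\la\le e^{C_2(1+t)}$, use Theorem \ref{thm:conc} with $\ep/C_2$ in place of $\ep$ and a large $A\ge1/\ep$. Then $(\la|E|)^q\lesssim\Theta$. The complement of $E$ contributes $O(1)$, because $|B_{t+10}(y)|\lesssim\la^{C/\ep}$.
\end{proof}

To pass from kernels to operators when $p<1$, we need a version of Peetre's maximal inequality, see \cite{Tr}.

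\begin{lemma}\label{lem:peetre}
If $f\in L^2(M)$ has $P$-spectrum in $[0,2\la]$, then for all $j$ and $L$
\[
\la^{-j}|\nabla^jf(y)|\lesssim\Big(\la^n\int_{B_2(y)}\frac{|f(y')|^p\,dy'}{(1+\la d(y,y'))^{L}}\Big)^{1/p}+\la^{-L}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Put $w(y')=(1+\la\min(d(y,y'),1))^{-(L+n)/p}$ and $f^*=\sup w|f|$. This is finite, since $\|f\|_\infty\lesssim\la^{n/2}\|f\|_2$. Write $f=\psi(P/\la)f$ and use \eqref{eq:fc1}. This bounds the left side by $Cf^*+C\la^{-L}\|f\|_2$. For $y'\in B_1(y)$ it also gives
\[
w(y')|f(y')|\lesssim(f^*)^{1-p}\la^n\int_{B_2(y)}w^p|f|^p+\la^{-L}\|f\|_2 .
\]
For other $y'$ the last term alone is a bound. Take the supremum and solve for $f^*$.
\end{proof}

Fix an integer $L_0>n/p$. An \emph{atom} is a function $a$ supported in a ball $B=B_r(y_0)$, $r\le1$, such that
\[
|a|\le r^{-n/p},\qquad\Big|\int af\Big|\le r^{n-n/p+L_0}\|f\|_{C^{L_0}(B)}\quad\text{for all smooth }f .
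\]
By the atomic decomposition in each chart \cite{Go}, every $f\in C_0^\infty(M)$ is a sum $\sum c_ja_j$ of multiples of atoms, convergent in $L^2$, with $\sum|c_j|^p\lesssim\|f\|^p_{\hh^p}$.

\begin{prop}\label{prop:atom}
Let $\cT$ be either $\cos(tP)b(P)$ with $b$ a symbol of order $-s_p$, or $P^{-1}\sin(tP)b(P)$ with $b$ a symbol of order $1-s_p$. Assume that $b$ is even and $\supp\hat b\subset[-2,2]$. Then $\|\cT a\|_p^p\lesssim e^{C\ep t}\Theta$ for every atom $a$, with $C$ independent of $\ep$, uniformly for $b$ in bounded sets of symbols.
\end{prop}

\begin{proof}
By finite speed of propagation, $\cT a$ is supported in $B^*=B_{t+5}(y_0)$. All $L^p$ norms below are taken over $B^*$. Decompose $\cT=\sum\cT_\la$ dyadically in the spectrum of $P$, with $\cT_1$ containing the low frequencies.

By \eqref{eq:fc1}, $\|\cT_\la a\|_2\lesssim(1+t)\la^{n/p-n/2}$. Here we use the size of $a$ if $\la r\ge1$, and its cancellation otherwise. Since $|B^*|^q\lesssim\Theta$, H\"older's inequality settles the terms with $\la\le2e^{\ep t}$.

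For the other terms we use the identity
\[
2\sin(t\sigma)\sin(\sigma/\la)=\cos((t-1/\la)\sigma)-\cos((t+1/\la)\sigma).
\]
It shows that in both cases the kernel of $\cT_\la$ is a combination of $O(1)$ kernels $\la^{-s_p}K_\la(t',x,y)$ with $|t'-t|\le1/\la$. We treat one of them, and apply Lemma \ref{lem:peetre} in the variable $y$. The error term of that lemma contributes $O(\la^{-1})$ to $\|\cT_\la a\|_p^p$, because $|B^*|\lesssim\la^{C/\ep}$. This is summable, and we omit it. Note that
\[
-ps_p+n-np=1-\tfrac{p(n+1)}2 .
\]

If $\la r\le1$, the cancellation of $a$, Lemma \ref{lem:peetre} and \eqref{eq:Ia} give $\|\cT_\la a\|_p^p\lesssim(\la r)^p\Theta$. The sum of these terms is $O(\Theta)$.

If $\la r>1$, cover $B$ by balls of radius $1/\la$ and apply Lemma \ref{lem:peetre} on each. This gives, for any $L$,
\begin{equation}\label{eq:pt}
|\cT_\la a(x)|^p\lesssim\la^{1-\frac{p(n+1)}2}r^{-n}\int_{B_4(y_0)}\frac{|K_\la(t',x,y)|^p}{(1+\la d(y,B))^{L}}\,dy .
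\end{equation}
By \eqref{eq:Ia}, $\|\cT_\la a\|_p^p\lesssim\Theta$. We use this for the $O(1+t)$ values of $\la$ with $1<\la r\le e^{C_3(1+t)}$, where $C_3\ge2C_2$ is large.

Finally let $\la r>e^{C_3(1+t)}$. Let $\cN$ be the set of points of $B^*$ within $e^{C(1+t)}r$ of $W_t(y_0)$. If $C$ is large, then $d(x,W_{t'}(y))\ge r$ for $x\in B^*\setminus\cN$ and $y\in B_{2r}(y_0)$. In \eqref{eq:pt}, use \eqref{eq:Ib} for these $y$, and \eqref{eq:Ia} with the decay of the weight for the others. We get
\[
\|\cT_\la a\|^p_{L^p(B^*\setminus\cN)}\lesssim(\la r)^{-1}\Theta+\la^{-\kappa'} .
\]
Since $W_t(y_0)$ is an $e^{C(1+t)}$-Lipschitz image of a sphere, $|\cN|\le e^{C'(1+t)}r$, with $C'$ independent of $C_3$. Hence
\[
\|\cT_\la a\|^p_{L^p(\cN)}\lesssim|\cN|^q\big(\la^{-s_p}r^{n/2-n/p}\big)^p\le e^{C'(1+t)}(\la r)^{-(n-1)q}.
\]
For $C_3$ large, both bounds have sum $O(\Theta)$.
\end{proof}

\noindent\textit{Conclusion of the proof of Theorem \ref{thm:main}.}
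We may assume that $t\ge0$. Let $\phi$ be real and even, with $\hat\phi\in C_0^\infty(-1,1)$ equal to $1$ near $0$, and put $b_z=\langle\cdot\rangle^{-z}*\phi$. Then $b_z-\langle\cdot\rangle^{-z}$ is a Schwartz function, and $b_z(P)$ is a uniform, properly supported pseudo-differential operator of order $-\re z$. We claim that
\[
\cos(tP)b_{s_p}(P)\qquad\text{and}\qquad P^{-1}\sin(tP)b_{s_p-1}(P)
\]
map $\hh^p$ to $L^p$ with the bound in \eqref{eq:main}.

For $p\le1$ this is Proposition \ref{prop:atom}, since $q/p=1/p-1/2$ and $\ep$ is arbitrary. For $1<p\le2$, replace $s_p$ by $z(n-1)/2$ and multiply by $e^{z^2}$. On $\re z=0$ the operators have norm $O(1+t)$ on $L^2$. On $\re z=1$, Proposition \ref{prop:atom} applies with $p=1$. Complex interpolation between $L^2$ and $\hh^1$ \cite{Tay} gives the claim, and duality gives it for $p>2$. The same argument applies with any even Schwartz function $\varrho$, $\supp\hat\varrho\subset[-2,2]$, in place of the symbols.

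Let $s$ be $s_p$ or $s_p-1$, and put $\varrho=1-b_sb_{-s}$. Then
\[
f=b_s(P)f_1+\varrho(P)f_2,\qquad f_1=b_{-s}(P)(1+\varrho(P))f,\quad f_2=\varrho(P)f .
\]
By the continuity of pseudo-differential operators \cite{Go,Tr}, $\|f_1\|_{\hh^p}+\|f_2\|_{\hh^p}\lesssim\|f\|_{W^{s,p}}$. Applying this to $u_0$ and $u_1$ proves \eqref{eq:main}. \qed

\section{Proof of Theorem \ref{thm:sharp}}

The upper bound is Theorem \ref{thm:main}, and $\gamma_2=0$. The lower bounds come from the next inequality, which holds on every manifold of bounded geometry.

\begin{prop}\label{prop:lower}
Let $0<p<2$ and $q=1-p/2$. For all $y\in M$ and $T\ge1$,
\[
\int_0^T\int_{S_yM}J(s,\omega)^q\,d\omega\,ds\lesssim T\,\cM_p(T)^p .
\]
If $p>1$, the same holds with $\cM_{p'}(T)$ in place of $\cM_p(T)$.
\end{prop}

\begin{proof}
For $0\le t\le T$, the norm of $\cos(tP)b_{s_p}(P):\hh^p\to L^p$ is $O(\cM_p(T))$. If $p>1$, it is also $O(\cM_{p'}(T))$ by duality. Fix $m\not\equiv0$, and let $f=k_\la(\cdot,y)$ be the function \eqref{eq:fc2} for $\psi(\sigma)=|\sigma|^{s_p}m(|\sigma|)$. It is a rescaled Schwartz function with spectrum in an annulus, multiplied by $\chi_0$, so $\|f\|_{\hh^p}\lesssim\la^{n-n/p}$. Hence $v=\la^{s_p}\cos(tP)b_{s_p}(P)f$ satisfies
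\begin{equation}\label{eq:v}
\la^{1-\frac{p(n+1)}2}\int_0^T\|v(t)\|_p^p\,dt\lesssim T\,\cM_p(T)^p .
\end{equation}
We keep $T$ fixed and let $\la\to\infty$. By \eqref{eq:KV}, $\|v(t)-\re V(t)\|_2\le C_T\la^{n/2-1}$.

By Sard's theorem, almost every $x$ is a regular value of $\exp_y$. Such a point is joined to $y$ by finitely many geodesics of length less than $T$, with lengths $s_i(x)$ and initial directions $\omega_i(x)$. Where two lengths agree their gradients differ, so the lengths are distinct for almost every $x$.

Fix such an $x$ and let $t=s_i(x)-\sigma/\la$, $|\sigma|\le1$. For large $\la$ we have $x\notin\Sigma$, since otherwise a limit of directions in $\Omega$ would make $x$ a critical value. The sum in Lemma \ref{lem:sp} then has one term, and
\[
\la^{-\frac{n+1}2}\re V(t,x,y)\longrightarrow J(s_i,\omega_i)^{-1/2}\re\big(\zeta(s_i,\omega_i)F(\sigma)\big).
\]
For $|\zeta|=1$ the function $\re(\zeta F)$ is analytic and not identically zero. So $\int_{-1}^1|\re(\zeta F)|^p\ge c>0$, with $c$ depending only on $m$, $n$ and $p$.

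The set of $(t,x)$ with $|t-s_i(x)|\le1/\la$ for some $i$ has measure at most $C_T/\la$. By H\"older's inequality, the difference $v-\re V$ on this set contributes $o(1)$ to \eqref{eq:v}. By Fatou's lemma and the area formula, the lower limit of the left side of \eqref{eq:v} is at least a fixed multiple of
\[
\int_M\sum_iJ(s_i,\omega_i)^{-p/2}\,dx=\int_0^T\int_{S_yM}J^q\,d\omega\,ds .\qedhere
\]
\end{proof}

The function $J$ descends to $SM_0$, so we may average Proposition \ref{prop:lower} over $y\in M_0$. Ma\~n\'e's formula \cite{Ma} states that the average number of geodesics of length at most $T$ between two points of $M_0$ has exponential growth rate $h$. Equivalently,
\[
\lim_{T\to\infty}\frac1T\log\int_0^T\int_{SM_0}J(s,v)\,dv\,ds=h .
\]
For $s\le T$ we have $J\le e^{n\Lambda T}$, and so $J^q\ge e^{-pn\Lambda T/2}J$. Thus $p\gamma_p\ge h-pn\Lambda/2$. Together with the upper bound, this proves both formulae for $h$.

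It remains to prove the bound involving $h_L$. Let $\tilde J(t,v)$ be the volume expansion of $U(t,v)$ on the vertical Lagrangian plane $\mathcal V$ of Jacobi data with zero position. We use the twist property \cite[Chapter 2]{Pa}: for every Lagrangian plane $\mathcal E$, the times at which $U(t,v)\mathcal E\cap\mathcal V\ne0$ are isolated. By compactness of the bundle of Lagrangian planes over $SM_0$, it implies
\begin{equation}\label{eq:twist}
\int_t^{t+1}J(s,v)^q\,ds\gtrsim\tilde J(t,v)^q .
\end{equation}

Let $E^s\oplus E^c\oplus E^u$ be the Oseledets splitting, and let $\chi^+(v)$ be the sum of the positive Lyapunov exponents. The space $E^s$ is isotropic, hence contained in a Lagrangian plane. The twist property, Fubini's theorem and invariance of the Liouville measure give $\mathcal V\cap E^s=0$ almost everywhere. Taking symplectic complements, we see that $\mathcal V+E^s+E^c$ is the whole space. So the exponents of $\mathcal V$ include all the positive ones, with multiplicity, and no negative one. Consequently $t^{-1}\log\tilde J\to\chi^+$ almost everywhere. Jensen's inequality, dominated convergence and Pesin's formula $h_L=\int\chi^+$ give
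\[
\liminf_{t\to\infty}\frac1t\log\int_{SM_0}\tilde J(t,v)^q\,dv\ge qh_L .
\]
By \eqref{eq:twist} and Proposition \ref{prop:lower}, $\gamma_p\ge h_L(1/p-1/2)$ for $p<2$, and $\gamma_{p'}$ has the same lower bound for $1<p<2$. \qed

\section{Proof of Theorem \ref{thm:neg}}

Put $\wp=\Pr(-p\psi^u/2)$. Testing with the Liouville measure gives $\wp\ge0$. On the universal covering let $r=d(y,\cdot)$. For $t\ge1$, $J(t,v)$ is comparable to $\exp\int_0^t\psi^u(\Phi_sv)\,ds$, and
\[
\int_t^{t+1}\int_{S_yM}J^q\,d\omega\,ds=\int_{t\le r\le t+1}J^{-p/2}\,dx .
\]
By bounded distortion, the growth rate of this integral is, uniformly in $y$, the critical exponent of the Poincar\'e series with H\"older potential $-p\psi^u/2$. This exponent equals $\wp$ \cite[Chapter 6]{PPS}. Proposition \ref{prop:lower} gives $p\gamma_p\ge\wp$.

For the converse, repeat Section \ref{sec:main} with $\Theta=e^{(\wp+\ep)t}$. We still have $|B^*|^q\lesssim\Theta$, since $M$ is closed, and the integral in \eqref{eq:Ib} is still $O(\Theta)$. Only \eqref{eq:Ia} needs a new proof, for $t\ge1$ and $\la\ge e^{\ep t}$.

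As in B\'erard \cite{Be}, we use the Hadamard parametrix on the covering. For any $L$, the Cauchy data of $K_\la$ at $t=1$ agree, up to $O(\la^{n-L})$ in $H^1\times L^2$, with those of
\begin{equation}\label{eq:had}
\re\sum_{j\le L}\chi(r-t)\,a_j(x)\int e^{i\rho(r-t)}\rho^{\frac{n-1}2-j}m(\rho/\la)\,d\rho .
\end{equation}
Here $\chi\in C_0^\infty(-\frac12,\frac12)$ equals $1$ near $0$, $a_0$ is a constant multiple of $J^{-1/2}$, and $\partial_r(a_j/a_0)=i\Delta a_{j-1}/(2a_0)$. These equations define the $a_j$ for all $r\ge1/2$.

We claim that $\log J$ and the $a_j/a_0$, with all covariant derivatives, grow at most polynomially in $r$. The Hessian $S=\nabla^2r$ is bounded and non-negative, and $\nabla_{\partial_r}S+S^2+R(\cdot,\partial_r)\partial_r=0$. Differentiating $k$ times gives
\[
\nabla_{\partial_r}\nabla^kS+S\cdot\nabla^kS=F_k .
\]
Here $S\cdot$ is the sum of the actions of $S$ on the arguments, and $F_k$ is a polynomial in $\partial_r$, derivatives of the curvature, and $S,\dots,\nabla^{k-1}S$. Since $S\ge0$, we get $\partial_r|\nabla^kS|\le|F_k|$, and polynomial growth follows by induction. The same argument shows that if $\partial_rf$ and all its derivatives grow polynomially, then so do $f$ and its derivatives. Apply this to $\partial_r\log J=\tr S$, and then successively to the $a_j/a_0$. This proves the claim.

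Sum \eqref{eq:had} over the deck group. By the energy estimate on $M$, the sum differs from $K_\la$ in $L^2$ by at most $C_L(1+t)^{C_L}e^{Ct}\la^{n-L}$, where $C$ does not depend on $L$. For $\la\ge e^{\ep t}$ and $L$ large this is negligible. Since $p\le1$, the $p$-th power of the $L^p(M)$ norm of the sum is at most the corresponding integral of \eqref{eq:had} on the covering. Hence
\[
I_\la(0)\lesssim1+(1+t)^{C_L}\sup_{|s-t|\le1/2}\int_{S_yM}J(s,\omega)^q\,d\omega\lesssim\Theta .
\]
This is \eqref{eq:Ia}, and so $p\gamma_p\le\wp$. \qed

\begin{thebibliography}{99}
\small

\bibitem{An} N. Anantharaman, Entropy and the localization of eigenfunctions, Ann. of Math. 168 (2008).

\bibitem{BGP} D. Bambusi, S. Graffi, T. Paul, Long time semiclassical approximation of quantum flows: a proof of the Ehrenfest time, Asymptot. Anal. 21 (1999).

\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, A stationary set method for estimating oscillatory integrals, arXiv:2103.08844.

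\bibitem{Be} P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, Math. Z. 155 (1977).

\bibitem{BTV} T. Bruno, A. Tabacco, M. Vallarino, Endpoint results for Fourier integral operators on noncompact symmetric spaces, arXiv:1609.07401.

\bibitem{BD} K. Burns, V. Donnay, Embedded surfaces with ergodic geodesic flows, Internat. J. Bifur. Chaos 7 (1997).

\bibitem{CM} R. Cluckers, D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, Duke Math. J. 156 (2011).

\bibitem{CoR} M. Combescure, D. Robert, Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow, Asymptot. Anal. 14 (1997).

\bibitem{CLR} G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, Illinois J. Math. 44 (2000).

\bibitem{CR} S. Coriasco, M. Ruzhansky, Global $L^p$ continuity of Fourier integral operators, Trans. Amer. Math. Soc. 366 (2014).

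\bibitem{DS} D. Dos Santos Ferreira, W. Staubach, Global and local regularity of Fourier integral operators on weighted and unweighted spaces, Mem. Amer. Math. Soc. 229 (2014).

\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge Univ. Press, 1998.

\bibitem{DMM} L. van den Dries, A. Macintyre, D. Marker, The elementary theory of restricted analytic fields with exponentiation, Ann. of Math. 140 (1994).

\bibitem{Go} D. Goldberg, A local version of real Hardy spaces, Duke Math. J. 46 (1979).

\bibitem{Gr} M. Gromov, Entropy, homology and semialgebraic geometry, Ast\'erisque 145--146 (1987).

\bibitem{HPR} A. Hassell, P. Portal, J. Rozendaal, Off-singularity bounds and Hardy spaces for Fourier integral operators, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Io} A. D. Ionescu, Fourier integral operators on noncompact symmetric spaces of real rank one, J. Funct. Anal. 174 (2000).

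\bibitem{LRSY} N. Liu, J. Rozendaal, L. Song, L. Yan, Local smoothing and Hardy spaces for Fourier integral operators on manifolds, J. Funct. Anal. 286 (2024).

\bibitem{Ma} R. Ma\~n\'e, On the topological entropy of geodesic flows, J. Differential Geom. 45 (1997).

\bibitem{Mi} A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, J. Fac. Sci. Univ. Tokyo 27 (1980).

\bibitem{NZ} S. Nonnenmacher, M. Zworski, Quantum decay rates in chaotic scattering, Acta Math. 203 (2009).

\bibitem{Pa} G. P. Paternain, \emph{Geodesic Flows}, Birkh\"auser, 1999.

\bibitem{PPS} F. Paulin, M. Pollicott, B. Schapira, \emph{Equilibrium States in Negative Curvature}, Ast\'erisque 373 (2015).

\bibitem{PS} M. Peloso, S. Secco, Boundedness of Fourier integral operators on Hardy spaces, Proc. Edinb. Math. Soc. 51 (2008).

\bibitem{Pe} J. C. Peral, $L^p$ estimates for the wave equation, J. Funct. Anal. 36 (1980).

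\bibitem{PRS} M. Pramanik, K. M. Rogers, A. Seeger, A Calder\'on--Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators, Studia Math. 202 (2011).

\bibitem{Ra} J. Ralston, Gaussian beams and the propagation of singularities, MAA Stud. Math. 23 (1982).

\bibitem{RS} M. Ruzhansky, M. Sugimoto, A local-to-global boundedness argument and Fourier integral operators, J. Math. Anal. Appl. 473 (2019).

\bibitem{SSS} A. Seeger, C. D. Sogge, E. M. Stein, Regularity properties of Fourier integral operators, Ann. of Math. 134 (1991).

\bibitem{Tao} T. Tao, The weak-type $(1,1)$ of Fourier integral operators of order $-(n-1)/2$, J. Aust. Math. Soc. 76 (2004).

\bibitem{Tay} M. Taylor, Hardy spaces and bmo on manifolds with bounded geometry, J. Geom. Anal. 19 (2009).

\bibitem{Tr} H. Triebel, \emph{Theory of Function Spaces II}, Birkh\"auser, 1992.

\bibitem{Yo} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).

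\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
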